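\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{coro}[defi]{Corollary}
\newcommand{\dem}{\noindent{\bf Proof. }}
\newcommand{\cqfd}{\hfill$\Box$\medskip}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\Pol}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\Y}{\mathcal Y}
\newcommand{\K}{\mathcal K}
\newcommand{\tS}{\widetilde\Sigma}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\sg}{\operatorname{sg}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\eps}{\varepsilon}
\title{Persistent infinite families of closed geodesics\\ on flat surfaces and in polygons.}
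\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract:} A half-translation surface contains infinitely many flat cylinders, but much less is known about flat cone surfaces with arbitrary holonomy. We prove that, in every genus and for every number $n\geqslant2$ of cone points, an open and dense set of flat cone surfaces has infinitely many cylinders of closed geodesics, whose number grows at least linearly with the length. The same holds for periodic billiard trajectories in an open and dense set of $n$-gons, for every $n\geqslant3$, and in particular of triangles. The proof degenerates a variation of holonomy along a Teichm\"uller ray, then along a horocycle, onto an explicit model carried by a finite fat graph.\footnote{Keywords: flat cone surface, half-translation structure, closed geodesic, polygonal billiard, fat graph. AMS codes 30F30, 32G15, 37C83, 37D40, 53C22.}

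\section{Introduction.}

This article is about the closed geodesics of Euclidean cone metrics whose holonomy is unrestricted. When the holonomy is $\{\pm\mathrm{Id}\}$, flat cylinders are a basic tool. They are one of the building blocks in the classification of flat laminations \cite{Mor}, they are central to the rigidity results of \cite{DLR}, and their number grows quadratically \cite{Mas88}. Whether a general flat surface has closed geodesics avoiding the cone points, and how many, is part of the first problem in \cite[\S10]{Zor}. The second problem asks the same for billiards in general polygons.

Let $\F_{g,n}$ be the space of isotopy classes of Euclidean metrics on a closed oriented surface of genus $g$ with a set $\Sigma$ of $n$ labelled cone points, of arbitrary angles. We always assume $n\geqslant2$, and $n\geqslant3$ if $g=0$. Let $\Pol_n\subset\RR^{2n}$, with $n\geqslant3$, be the space of simple plane $n$-gons. The double of a polygon is a flat sphere, whose geodesics project to billiard trajectories.

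\begin{defi}
A cylinder of a flat surface $S$ is a maximal family of parallel primitive closed geodesics of $S-\Sigma$, not necessarily simple. It is stable if its geodesics are null-homologous in $S-\Sigma$. We denote by $N(S,L)$ the number of stable cylinders of circumference at most $L$. For a polygon, we take $S$ to be its double.
\end{defi}

The holonomy of a null-homologous curve is a translation for every flat metric, so a stable cylinder survives all small perturbations (see \cite{GSV,Hoo} for billiards). The size of the allowed perturbations depends on the cylinder. Our main result is that, nevertheless, having infinitely many of them is a robust property near any given surface.

\begin{theo}\label{main}
Each of the spaces $\F_{g,n}$ and $\Pol_n$ has an open and dense subset whose elements $S$ all satisfy
$$\liminf_{L\to+\infty}\frac{N(S,L)}{L}>0.$$
\end{theo}

Thus, outside a closed nowhere dense set, every triangle has infinitely many families of periodic billiard trajectories. The locally $\CAT(0)$ metrics, with all angles greater than $2\pi$, form an open subset of $\F_{g,n}$, so the theorem applies to them. It also applies to convex polyhedra (see Corollary \ref{polyhedra}), although most of these have no simple closed geodesic \cite{Gal}. An exceptional set is necessary, since right triangles have no stable trajectory \cite{Hoo}. We do not prove that it has measure zero.

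Periodic trajectories have been constructed in triangles whose angles are at most $100$ degrees \cite{Sch} and near the isosceles triangles \cite{HS}. The recent preprint \cite{For26} gives an argument by contradiction for the existence of one closed regular geodesic on every flat cone surface. We do not use it. To our knowledge, no nonempty open subset of $\Pol_n$ or $\F_{g,n}$ was known on which there are always infinitely many cylinders.

\medskip

In Section \ref{defs}, we introduce toric configurations. These are finite and open conditions which force a linear number of closed geodesics; geometrically, they describe an immersed slit torus whose loops are all null-homologous. In Section \ref{dense}, we approximate any flat surface by one that is covered by a half-translation surface with dense orbit in its stratum. In Section \ref{bend}, we vary the holonomy and renormalise by the Teichm\"uller flow, so that small rotations degenerate into vertical shears. We call the limit a bending, and show that a toric configuration for the limit gives one on a nearby flat surface. In Section \ref{model}, we build one bending with a toric configuration, from a fat graph with six vertices. In Section \ref{twist}, we show that twisting along a cylinder drives the limits of Section \ref{bend} towards this model. The last section assembles the proof.

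\section{Definitions.}\label{defs}

\subsection{Flat cone surfaces and polygons.}\label{flat}

We refer to \cite{Tro,Vee93}. Let $S\in\F_{g,n}$ have cone points $z_1,\dots,z_n$, of angles $2\pi\kappa_1,\dots,2\pi\kappa_n$. It has a geodesic triangulation with vertex set $\Sigma$, and the lengths of the edges are local coordinates on $\F_{g,n}$. All our triangulations have vertex set $\Sigma$. A geodesic segment of length $L$ crosses $O(1+L)$ triangles.

Write $\Pi=\pi_1(S-\Sigma)$. We add to the universal cover of $S-\Sigma$ the set $\tS$ of vertices of the lifted triangulation. The developing map $D$, with values in $\CC=\RR^2$, extends to $\tS$. The rotational part of the holonomy is a character $\rho:H_1(S-\Sigma;\ZZ)\to U(1)$.

Suppose that no $\kappa_j$ is an integer, which is an open and dense condition. For $v\in\tS$, the point $D(v)$ is then the unique fixed point of the holonomy of the stabiliser of $v$. Hence every small deformation of the holonomy of the free group $\Pi$ is realised by moving the vertices. This has two consequences.

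\medskip
\noindent(F1) Every small smooth variation of $\rho$ is realised by a smooth variation of $S$.

\noindent(F2) If $S$ varies in a neighbourhood with $\rho$ fixed, the class of $dD$ in $H^1(S-\Sigma;\CC_\rho)$ is not confined to a countable union of proper complex subspaces.
\medskip

Both remain true among doubles of polygons. Indeed, the angles may be varied freely subject to their sum. If the directions $\theta_j$ of the sides are fixed, their lengths $l_j$ range over an open subset of the real vector space $\{\sum l_je^{i\theta_j}=\sum l_je^{-i\theta_j}=0\}$. The decomposition of the double into two faces identifies the complexification of this space with $H^1(S,\Sigma;\CC_\rho)=H^1(S-\Sigma;\CC_\rho)$.

\subsection{Toric configurations.}

Fix a triangulation. A \emph{corridor} is the sequence of lifted edges crossed by a path in the universal cover which never leaves a triangle through the edge by which it entered. The path co-orients these edges, and divides their endpoints into \emph{left} and \emph{right} vertices of the corridor. Suppose that the triangulation is geodesic. If an oriented line has the images under $D$ of the left vertices strictly on its left, and those of the right vertices strictly on its right, then it is the development of a geodesic which runs through the corridor.

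\begin{defi}\label{toric}
A toric configuration for a map $P:\tS\to\RR^2$ consists of elements $w_1,w_2\in[\Pi,\Pi]$, a co-oriented edge $e$, corridors $K_i$ from $e$ to $w_ie$, and $v,v'\in\tS$ such that, with $\tau_i=P(w_iv)-P(v)$:

\medskip\noindent
$(1)$ $v$ is a right vertex of $K_1$ and a left vertex of $K_2$, while $w_1v'$ is a left vertex of $K_1$ and $w_2v'$ is a right vertex of $K_2$;

\noindent
$(2)$ $\det(\tau_2,\tau_1)>0$, and $P(v)-P(v')=(1-A)\tau_1+(1-B)\tau_2$ with $0<A,B<1$;

\noindent
$(3)$ for every line meeting the segment $[P(v)-\tau_1,P(v)-\tau_2]$ and directed by a vector of $[\tau_1,\tau_2]$, and for $i=1,2$, the image of each left (resp.\ right) vertex of $K_i$ other than $v$ and $w_iv'$ lies strictly on the left (resp.\ right) of this line.
\end{defi}

These conditions involve finitely many values of $P$. They are open, and invariant under orientation-preserving affine maps.

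\begin{lemm}\label{count}
Let $Q$ be a finite cover of a flat surface $S$, branched only over the cone points, all of whose preimages are marked. If the developing map of $Q$ has a toric configuration for some geodesic triangulation, then $\liminf N(S,L)/L>0$.
\end{lemm}

\dem Since $w_i\in[\Pi,\Pi]$, its holonomy is the translation by $\tau_i$. Assume $D(v)=0$. Let $p,q$ be coprime positive integers such that $r=Aq-Bp$ lies in $[0,1[$. Put $\tau=p\tau_1+q\tau_2$ and $\lambda(z)=\det(\tau,z)/\det(\tau_2,\tau_1)$. Then
$$\lambda(\tau_1)=q,\quad\lambda(\tau_2)=-p,\quad\lambda(D(w_1v'))=p+r,\quad\lambda(D(w_2v'))=-q+r.$$
Choose $t_0\in\;]r,1[$, and let $t\in(t_0+\ZZ)\,\cap\;]-q,p[$. Then $-q+r<t<p+r$. The line $\{\lambda=t\}$, directed by $\tau$, is among those of $(3)$, and its left side is $\{\lambda>t\}$. It therefore runs through $K_1$ if $t>0$ and through $K_2$ if $t<0$. Applying $w_1^{-1}$, resp.\ $w_2^{-1}$, replaces $t$ by $t-q$, resp.\ $t+p$. This is the rotation by $p$ modulo $p+q$. It closes up after $p$ steps of the first kind and $q$ of the second, and we obtain a null-homologous closed geodesic of length $|\tau|$.

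The number of such pairs with $p+q\leqslant M$ is at least a constant times $M$, for $M$ large. If $A/B$ is irrational, take $p=\lfloor qA/B\rfloor$, which is prime to $q$ for a set of $q$ of density $6/\pi^2$ (see \cite{Wat}). If $A/B=p_0/q_0$ in lowest terms, take the positive solutions of $p_0q-q_0p=1$, for which $r=B/q_0$.

Finally, each cylinder comes from boundedly many pairs. Fix an oriented cylinder of $Q$ and one of its crossings with an edge. If the geodesic of $(p,q)$ is a multiple of a geodesic of this cylinder, that crossing corresponds to some position in $K_1$ or $K_2$. Since $K_1$ and $K_2$ pass on opposite sides of $v$, this position and the sequence of edges crossed afterwards determine all later choices between $K_1$ and $K_2$, hence $p/q$. There are finitely many positions. Moreover, the number of cylinders of $Q$ above a cylinder of $S$ is at most the degree of the cover.\cqfd

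\subsection{Half-translation surfaces.}\label{known}

Let $\Q=\Q(k_1,\dots,k_m)$ be a stratum of holomorphic quadratic differentials whose orders $k_j$ are all odd. If $Q\in\Q$ and $(X,\omega)$ is its orientation double cover, then $\Q$ is locally modelled on the anti-invariant part $H^1_-(X;\CC)$ of the absolute cohomology. Bundles over $\Q$ are understood in the orbifold sense. We write $g_t=\operatorname{diag}(e^{-t},e^t)$, and $\nu$ for the Masur--Veech probability measure on the unit area locus. We use the following results.

\medskip
\noindent(Q1) A stratum with at least three zeros, of any positive orders whose sum is divisible by $4$, is nonempty \cite{MS}. With at least five zeros and genus at least five, it is connected \cite{Lan}. We assume the latter of $\Q$.

\noindent(Q2) The $\mathrm{GL}_2^+(\RR)$-orbit closures are affine invariant submanifolds, and every closed invariant set is a finite union of them \cite{EMM}.

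\noindent(Q3) The tangent space $V\subset H^1_-(X;\CC)$ of an orbit closure is defined over a real number field. Its distinct Galois conjugates are flat subbundles in direct sum \cite{Wri}, and each of them is the sum of its $(1,0)$ and $(0,1)$ parts \cite{Fil}.

\noindent(Q4) If $Q$ has area one and dense orbit, then for almost every rotation $r_\theta$, the ray $(g_tr_\theta Q)_{t\geqslant0}$ equidistributes for $\nu$ \cite{CE}.

\noindent(Q5) For $\nu$ and $g_t$, the Lyapunov exponents of the Kontsevich--Zorich cocycle on the quotient $H^1_-(X;\RR)/\RR\operatorname{Re}\omega$ are less than $1$ \cite{For02}.

\noindent(Q6) The monodromy of $\Q$ on $H_1(Q;\ZZ)$ has finite index in the symplectic group \cite[Th.~1.1]{Gut}. In particular it is irreducible on $H_1(Q;\RR)$.

\noindent(Q7) On each component of the space of surfaces of given area in a stratum, with a marked horizontal separatrix, the Teichm\"uller flow is ergodic \cite{Mas82,Vee86}. So the horocycle flow is mixing there, by Moore's theorem. For almost every surface, there is no horizontal saddle connection and the horizontal flow of the (connected) orientation cover is uniquely ergodic \cite{Mas92}.

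\section{Surfaces of finite holonomy with dense orbit.}\label{dense}

If the character $\rho$ of $S$ has order $N=2^k$, with $k\geqslant 3$, it defines a cyclic cover $(X,\omega)$ of $S$, which is a translation surface. We denote by $Q_S$ the quotient of $X$ by the deck transformation of order two. It is a half-translation surface covering $S$.

The proof below follows the method of Mirzakhani and Wright \cite{MW}. In positive genus, the density of the generic orbit is also a case of a theorem of Apisa and Aygun \cite{AA}.

\begin{prop}\label{approx}
Let $\U$ be a nonempty open subset of $\F_{g,n}$ or $\Pol_n$, and let $n_0\geqslant0$. There is $S\in\U$, with no integer $\kappa_j$ and with $\rho$ of order a power of two, such that:

\medskip\noindent
$\bullet$~ every point of $Q_S$ above a cone point is a zero of odd order at least $9$;

\noindent
$\bullet$~ there are at least $n_0+8$ zeros above $z_1$, their order $k_1$ is $1$ modulo $4$, and no other zero has order $k_1$;

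\noindent
$\bullet$~ the orbit of $Q_S$ is dense in its stratum, which is connected.
\end{prop}

\dem Shrink $\U$ so that no $\kappa_j$ is an integer and $\kappa_1/\kappa_j\notin2^\ZZ$ for $j\neq1$. By (F1), choose $S^0\in\U$ whose character $\rho^0$ has odd order $d$. The loop around $z_1$ is part of a basis of $H_1(S-\Sigma;\ZZ)$, which has rank at least two. So there are surfaces $S$ arbitrarily close to $S^0$ such that $\rho$ has order $N=2^k$ and, writing $\kappa_j=p_j/2^{a_j}$ in lowest terms, $p_1\equiv3\bmod4$ and $N/2^{a_1}\geqslant n_0+8$. The numbers $\kappa_j$ of $S^0$ are not dyadic, so all $p_j$ are large if $S$ is close to $S^0$. There are $N/2^{a_j}$ points of $Q_S$ above $z_j$, and they have order $p_j-2$. This gives the first two assertions, and connectedness by (Q1).

Let $E_a\subset H^1(X;\CC)$ be the eigenspace of the deck group for $\rho^a$. Then $H^1_-$ is the sum of the $E_a$ with $a$ odd, and $E_1\simeq H^1(S-\Sigma;\CC_\rho)$. By (F2), we may assume that $[\omega]$ lies in no proper subspace of $E_1$ defined over $\overline{\mathbb Q}$. The tangent space $V$ of the orbit closure contains $[\omega]$, so it contains $E_1$ by (Q3). Hence each $E_a$, with $a$ odd, lies in a Galois conjugate of $V$. As the conjugates are in direct sum, they are the spaces $\bigoplus_{b\in aH}E_b$ for some subgroup $H$ of $(\ZZ/N)^\times$. Since $V$ is real, $-1\in H$. We must show that $H$ is the whole group.

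Let $\alpha_\pm\in E_{1\pm2d}$ be holomorphic forms. By (Q3), $\alpha_+$ extends to a family of holomorphic forms along a Teichm\"uller geodesic whose classes stay in the same conjugate of $V$. By the Ahlfors--Rauch formula, the cup product of the derivative of this family with $\alpha_-$ is a nonzero multiple of
$$I=\int_X\alpha_+\alpha_-\,\overline\omega/\omega.$$
The space $E_{1-2d}$ pairs only with $E_{2d-1}$. Hence, if $I\neq0$, then $(1-2d)/(1+2d)\in H$. This element is $5$ modulo $8$, so together with $-1$ it generates $(\ZZ/N)^\times$.

It remains to find $\alpha_\pm$ with $I\neq0$. For $S$ near $S^0$ and a unitary character $\chi$ near $\rho^0$, consider the multivalued holomorphic forms on $S-\Sigma$ with multiplier $\chi$ which are square integrable. Near $z_j$ they are $z^{\mu_j-1}f(z)dz$, where $f$ is holomorphic and $\mu_j\in\;]0,1[$ depends continuously on $\chi$. They are the sections of a line bundle of degree $2g-2+\sum(1-\mu_j)>2g-2$. So they form a continuous vector bundle over the pairs $(S,\chi)$. Choose a continuous section $\alpha(S,\chi)$ equal to $dD$ at $(S^0,\rho^0)$, and let $\alpha_\pm=\alpha(S,\rho^{1\pm2d})$. When $S\to S^0$, we have $\rho^{1\pm2d}\to\rho^0$. By dominated convergence, $I/N$ tends to a nonzero multiple of the area of $S^0$.\cqfd

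From now on, $\Q$ denotes a stratum as in this proposition. The absolute constant $n_0$ is fixed in Section \ref{embed}.

\section{Bendings of a half-translation surface.}\label{bend}

\subsection{The bundle of bendings.}

Let $Q\in\Q$, with set of zeros $\Sigma$, group $\Pi=\pi_1(Q-\Sigma)$ and developing map $(x,y)$. For $\gamma\in\Pi$, we have $(x,y)\circ\gamma=\sg(\gamma)(x,y)+\text{const}$, with $\sg(\gamma)=\pm1$.

\begin{defi}
A bending of $Q$ is a function $F:\tS\to\RR$, defined modulo affine functions of $x$, such that for every $\gamma\in\Pi$ there are real numbers $b(\gamma)$ and $c(\gamma)$ with
$$\sg(\gamma)\,F\circ\gamma=F+b(\gamma)\,x+c(\gamma).$$
The homomorphism $b\in H^1(Q-\Sigma;\RR)$ is its shear class, denoted by $\sh F$.
\end{defi}

A change of sign of the developing map is accompanied by a change of sign of $F$. The maps $P_s=(x,y+sF)$, for $s\in\RR$, are equivariant for affine representations whose linear parts are vertical shears up to sign. Every vertex is fixed by an element with $\sg=-1$. So $F$ is determined by the values of $b$ and $c$ on a free basis of $\Pi$, and these are arbitrary. The bendings therefore form a vector bundle $\V$ over $\Q$. A sequence $(Q_j,F_j)$ converges when $Q_j$ converges and, with the vertices identified by a common geodesic triangulation, suitable representatives of $F_j$ converge at each vertex. The kernel of $\sh$ is $H^1_-(X;\RR)/\RR\,dx$.

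A matrix $M=\left(\begin{smallmatrix}p&0\\q&r\end{smallmatrix}\right)$ with $p,r>0$ acts by $M(Q,F)=(MQ,rF)$. This composes $P_s$ with $M$, and multiplies $\sh F$ by $r/p$.

We sometimes extend $F$ affinely to the triangles of a geodesic triangulation. Then
\begin{equation}\label{grad}
(\partial_xF)\circ\gamma=\partial_xF+b(\gamma),\qquad(\partial_yF)\circ\gamma=\partial_yF.
\end{equation}

\begin{defi}
A pair $(Q,F)\in\V$ is good if there are a geodesic triangulation of $Q$ and $s_0\in\RR$ such that $P_{s_0}$ has a toric configuration, and such that for all $s$ between $0$ and $s_0$, the map $P_s$ sends the vertices of each triangle to three non-collinear points.
\end{defi}

The set of good pairs is open in $\V$. It is invariant under the matrices $M$ above, and under multiplication of $F$ by a nonzero real number.

\subsection{Degeneration of a variation of holonomy.}\label{degen}

Let $S$ be given by Proposition \ref{approx}. Choose $\beta\in H^1(S-\Sigma;\ZZ)$ equal to $1$ on the loop around $z_1$. By (F1), there is a smooth path $S_\eps$ in $\U$, with $S_0=S$, whose character is $\rho\,e^{i\eps\beta}$. We identify these surfaces by maps which are affine on the triangles of a fixed triangulation, and choose developing maps $D_\eps$ depending smoothly on $\eps$. By (Q4), after a similarity, $Q_0=Q_S$ has area one and the ray $Q_t=g_tQ_0$ equidistributes. Write $D_0=(x,y)$.

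Differentiating the equivariance of $D_\eps$ shows that
$$F_0=\partial_\eps|_{\eps=0}\operatorname{Im}D_\eps$$
is a bending of $Q_0$, whose shear class is the pull-back of $\beta$. Put $(Q_t,F_t)=g_t(Q_0,F_0)$, so that $F_t=e^tF_0$ and $\sh F_t=e^{2t}\beta$. Fix a continuous norm on $\V$. As $\beta$ is a nonzero integral class, each compact set $\K\subset\Q$ has a constant $c_\K>0$ such that
\begin{equation}\label{lower}
\|F_t\|\geqslant c_\K\,e^{2t}\quad\text{whenever }Q_t\in\K.
\end{equation}
A \emph{limit pair} is a limit in $\V$ of $(Q_t,F_t/\|F_t\|)$ along a sequence of times tending to $+\infty$. (A similar contraction of the Euclidean group onto the Heisenberg group is used, for another purpose, in \cite{For26}.)

\begin{lemm}\label{limit}
For every set $\mathcal G$ of full $\nu$-measure, there is a limit pair $(Q,F)$ with $Q\in\mathcal G$ and $\sh F\neq0$.
\end{lemm}

\dem We first note that if $Q$ and $g_tQ$ lie in a compact set $\K$, with $t\geqslant0$, then
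\begin{equation}\label{crude}
\|g_t(Q,F)\|\leqslant C_\K\,e^{3t}\|(Q,F)\|.
\end{equation}
Indeed, the norm at $g_tQ$ is controlled by the values at boundedly many vertices. These are reached from a base point by paths which have length $O(e^t)$ on $Q$, and cross $O(e^t)$ triangles of $Q$. Normalise $F$ and $\partial_xF$ to vanish at the base point. By \eqref{grad}, $F$ is $O(e^{2t}\|F\|)$ at these vertices, and $g_t$ multiplies it by $e^t$.

Let $\widehat\nu$ be a weak limit of the time averages over $[0,T]$ of $(Q_t,F_t/\|F_t\|)$, along a sequence $T\to+\infty$. It is a probability measure projecting to $\nu$, and its support consists of limit pairs. So it suffices to show that $\widehat\nu$ is not carried by $\ker\sh$. Suppose that it is.

By (Q5), there is $\lambda\in\;]0,2[$ greater than all the exponents of $g_t$ on $\ker\sh$. Choose $\delta>0$ with $9\delta<(2-\lambda)(1-3\delta)$, and a compact set $\K\ni Q_0$ whose interior has measure greater than $1-\delta$. For $R$ large, the closed set
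$$\mathcal Z=\{(Q,F):\ \|F\|=1,\ Q\in\K,\ g_RQ\in\K,\ \|g_R(Q,F)\|\leqslant e^{\lambda R}\}$$
has interior, in the unit sphere bundle, of $\widehat\nu$-measure greater than $1-3\delta$. So for large $T$ in our sequence, the normalised trajectory spends a time at most $3\delta T$ outside $\mathcal Z$ before time $T$.

Select intervals of length $R$ successively in the following way: each one starts at the first time in $\mathcal Z$ which is not before the end of the previous one. Let $T'\geqslant(1-3\delta)T$ be the end of the last interval starting before $T$. There are at most $1+T/R$ gaps in $[0,T']$. Their total length is at most $3\delta T$, and $Q_t\in\K$ at their endpoints. By \eqref{lower} and \eqref{crude},
$$2T'\leqslant\lambda T'+9\delta T+(T/R)\log C_\K+O(1).$$
This is a contradiction if $R$, and then $T$, are large enough.\cqfd

\begin{lemm}\label{return}
If some limit pair is good, then for some arbitrarily small $\eps$, the pull-back of the metric $S_\eps$ to $Q_0$ has a geodesic triangulation with a toric configuration.
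\end{lemm}

\dem Let $(Q,F)$ be the limit pair, with its triangulation $\mathcal T$ and its number $s_0$. Let $t$ run through the corresponding sequence of times. For $t$ large, $\mathcal T$ gives a geodesic triangulation $\mathcal T_t$ of $Q_t$, hence of $Q_0$. For $s$ between $0$ and $s_0$, put $\eps=s/\|F_t\|$. By \eqref{lower}, $\eps=O(e^{-2t})$.

Consider the vertices of the toric configuration, together with those of one lift of each triangle of $\mathcal T$. Join them to a base point by polygonal paths. On $Q_0$, these become paths of horizontal variation $O(e^t)$ and vertical variation $O(e^{-t})$. We lift them so that the base point lies in a fixed fundamental domain.

On each lifted triangle of the fixed triangulation of $S$, the differential of $D_\eps$ in the coordinates $(x,y)$ is
$$L=r_{\eps m}\big(\mathrm{Id}+\eps B+O(\eps^2)\big).$$
Here the matrix $B$ takes finitely many values, and the integer $m$ changes by $\beta(\gamma)$ under a deck transformation $\gamma$ of $Q_0-\Sigma$. So $m=O(e^t)$ along our paths. Writing $L'=\partial_\eps|_{\eps=0}L$, we get
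\begin{align*}
L_{11}&=1+O(e^{-2t}),&L_{12}&=O(e^{-t}),\\
L_{21}&=\eps L'_{21}+O(e^{-3t}),&L_{22}&=1+\eps L'_{22}+O(e^{-2t}).
\end{align*}
Integrate along the paths, and write $(x_t,y_t)=(e^{-t}x,e^ty)$. Up to a translation, at all our vertices,
$$g_tD_\eps=\Big(x_t+O(e^{-2t}),\ y_t+s\,\frac{F_t}{\|F_t\|}+O(e^{-t})\Big).$$

There are affine functions $\ell_t$ such that $F_t/\|F_t\|-\ell_t(x_t)$ tends to $F$ at these vertices. As $F_0=O(e^{2t})$ there, we have $F_t/\|F_t\|=O(e^t)$, so the slope of $\ell_t$ is $O(e^t)$. Compose $g_tD_\eps$ with the affine map $(\xi,\zeta)\mapsto(\xi,\zeta-s\,\ell_t(\xi))$. The error in the first coordinate contributes only $O(e^{-t})$ to the second. The result therefore tends to $P_s$ at all our vertices, uniformly in $s$.

In particular, for $t$ large, the developed triangles of $\mathcal T_t$ do not degenerate while $s$ goes from $0$ to $s_0$. The set of $s$ for which $\mathcal T_t$ is realised by a geodesic triangulation of the perturbed metric contains $0$, is open, and is closed by this non-degeneracy. So it contains $s_0$. Finally, toric configurations are open and affinely invariant.\cqfd

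\section{A good bending carried by a finite graph.}\label{model}

\subsection{The graph.}

Take three horizontal segments $I_0,I_1,I_2$, each with its own chart in which it is $[-1,1]\times\{0\}$. Make each of the six endpoints a cone point of angle $3\pi$. At such a point there are two other horizontal prongs. The \emph{upper} one continues the segment with angle $\pi$ on its upper side, and the \emph{lower} one does so on its lower side. We call the sector between these two prongs \emph{free}.

Let $\eta>0$ be small. We join the prongs in pairs by six oriented horizontal edges, and attach to each of them an affine map from its initial chart to its final chart. The first three are as follows.
\begin{center}
\begin{tabular}{c|l|l|c|l}
edge&from&to&length&image of $(x,y)$\\\hline
$a_1$&$I_1$, right upper&$I_0$, left lower&$3$&$(x-5,\ y-5)$\\
$b_1$&$I_0$, right upper&$I_1$, right lower&$3$&$(5-x,\ x-y-5)$\\
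$c_1$&$I_1$, left lower&$I_1$, left upper&$8$&$(-10-x,\ x-y+5-\eta)$
\end{tabular}
\end{center}
The edges $a_2,b_2,c_2$ are their mirror images: replace $I_1$ by $I_2$, exchange upper and lower, and conjugate the maps by $(x,y)\mapsto(x,-y)$. We obtain a trivalent fat graph $G$. A thin neighbourhood of $G$ is an oriented half-translation surface with boundary.

Along each of the six edges, the true change of chart is of the form $\pm(x-x_0,y)$, whereas the attached map is
\begin{equation}\label{ell}
\pm\big(x-x_0,\ y-\ell(x)\big)
\end{equation}
for an affine function $\ell$ with integer slope.

For $i=1,2$, consider the loop
$$w_i=b_i\,c_i^{-1}\,b_i^{-1}\,a_i^{-1}\,c_i\,a_i,$$
based in $I_0$ and read from left to right; it runs through $I_0$ or $I_i$ between consecutive letters. It crosses every edge of $G$ equally often in both directions, so it is null-homologous in $G$. Let $v=(1,0)$ and $v'=(-1,0)$ be the endpoints of $I_0$. We develop both loops in the chart of $I_0$, using the attached maps in place of the true changes of chart. Let $P$ be the resulting position of the vertices that they meet and of $w_1v$, $w_2v$ and $v'$.

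\begin{lemm}\label{graph}
Push $w_1$ and $w_2$ off the vertices, above or below according to whether they use an upper or a lower prong. If $\eta$ is small, the conditions of Definition \ref{toric} hold for $P$, with the vertices passed by $w_i$ in place of the vertices of $K_i$.
\end{lemm}

\dem Follow the line $y=0$ along $w_1$. Its successive equations are:
\begin{center}
\begin{tabular}{c|c|c|c|c|c|c}
after&$b_1$&$c_1^{-1}$&$b_1^{-1}$&$a_1^{-1}$&$c_1$&$a_1$\\\hline
chart&$I_1$&$I_1$&$I_0$&$I_1$&$I_1$&$I_0$\\
$y=$&$-x$&$-5-\eta$&$x+\eta$&$x+\eta$&$5-2\eta$&$-2\eta$\\
left prong&upper&lower&lower&lower&upper&lower\\
right prong&lower&lower&upper&upper&upper&
\end{tabular}
\end{center}
In each of the first five charts, the line passes on the prescribed side of both points $(\pm1,0)$, at vertical distance at least $1-\eta$. The loop has length $40$, so the last column gives $\tau_1=(40,2\eta)$. By symmetry $\tau_2=(40,-2\eta)$.

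The loop $w_1$ leaves above $v$ and returns below $w_1v'$, and $w_2$ does the opposite. This is $(1)$. We have $\det(\tau_2,\tau_1)=160\eta$ and $P(v)-P(v')=(\tau_1+\tau_2)/40$, which is $(2)$. The lines of $(3)$ tend uniformly to $y=0$ as $\eta\to0$, so $(3)$ holds for $\eta$ small.\cqfd

We fix such an $\eta$ once and for all.

\subsection{Embedding the graph in the stratum.}\label{embed}

We recall how to \emph{add a handle} (see \cite{KZ,EMZ}). Cut a surface along an embedded segment from a zero to a regular point. Glue two opposite sides of a parallelogram to the two lips, and glue its other two sides to each other. The parallelogram becomes a non-separating cylinder, the \emph{handle}, and the order of the zero increases by $4$.

Write each function $\ell$ of \eqref{ell} as a finite sum $\sum\pm(x-\xi_k)$, where the $\xi_k$ are distinct interior points of the corresponding edge. This is possible because the slope of $\ell$ is an integer, and two terms of opposite signs give any small nonzero constant. We shall make a vertical curve cross $G$ at the points $\xi_k$, in directions to be specified below. Attach thin vertical bands to the neighbourhood of $G$, from the exit of each crossing to the entrance of the next, in any cyclic order. We get a closed vertical leaf $\Lambda$, in a surface whose boundary is made of horizontal and vertical segments and has only corners of angle $3\pi/2$. Its double $Y_0$ is a closed half-translation surface with only simple zeros. Let $n_0$ be their number. It is a multiple of $4$, and does not depend on $\Q$.

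Number the orders of $\Q=\Q(k_1,\dots,k_m)$ so that the first $n_0$ are equal to $k_1$. By (Q1), there is a surface $Y_1\in\Q(k_{n_0+1}-8,\dots,k_m-8)$. It has a saddle connection between two distinct zeros, which we make short and horizontal by a similarity. Slit $Y_1$ along it. Make a horizontal slit of the same length in a flat torus, and another in $Y_0$, disjoint from $G$ and meeting $\Lambda$ only at one endpoint $z$. Glue the three surfaces cyclically along the slits. This increases the orders of the two zeros by $4$.

Now add small handles to bring each zero to its order $k_j$ in $\Q$, except for $z$, which we leave at order $k_j-4$. This is possible for the simple zeros because $k_1\equiv1\bmod4$. We use segments which avoid $G$ and $\Lambda$ except at their origins, and which lie in the free sectors at the vertices of $G$. Call the resulting surface $Y_*$. It contains a vertical segment $J\subset\Lambda$, starting from $z$, which passes through all the points $\xi_k$.

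For $h>0$, let $Q^h\in\Q$ be obtained by adding along $J$ a rectangular handle of width $h$. It contains the graph $G$, each edge being lengthened by $h$ at each crossing. Consider the closed form on $Q^h$ which is $dx/h$ in the handle, for the chart in which $J$ points upwards, and zero elsewhere. Let $\varphi$ be a primitive of it on the universal cover. It is locally a function of $x$, so $\varphi\,dx$ is closed. Its primitive $F^h=\int\varphi\,dx$ is a bending of $Q^h$.

Along an edge of $G$, the function $F^h$ is affine outside the handle. On passing through the handle at $\xi_k$, it gains the affine function $\pm(x-\xi_k)+O(h)$, whose sign is determined by the direction in which $\Lambda$ crosses the edge. We choose these directions so that the signs are those in the expression of $\ell$.

\begin{prop}\label{good}
There is $h_0>0$ such that $(Q^h,F^h)$ is good for $0<h<h_0$.
\end{prop}

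\dem Normalise $F^h$ to vanish on the initial lift of $I_0$. By construction, at the vertices of Lemma \ref{graph}, the map $P_1=(x,y+F^h)$ tends to $P$ as $h\to0$. So the conclusion of that lemma holds for $P_1$ if $h$ is small. These vertices have $y=0$. Hence it also holds for every $P_s$ with $s>0$, which differs there from $P_1$ by a vertical dilation.

The pushed loops lie in a neighbourhood of $G$ cut open along the free sectors. This is a subset of $Q^h-\Sigma$ homotopy equivalent to $G$. So $w_1,w_2\in[\Pi,\Pi]$.

Choose a saddle connection crossing the interior of $I_0$ (any long one whose direction is close to a minimal direction will do), and complete it to a geodesic triangulation. Base the loops at the crossing point, let $e$ be the lifted edge through it, and let $K_i$ be the corridor of the pushed loop $w_i$. An edge of $K_i$ crosses the horizontal path $w_i$ transversally, or starts at one of its vertices on the side where the loop passes, or is an edge of this path along which the side changes. So a vertex of $K_i$ is either a vertex passed by $w_i$, or a left vertex with $y>0$, or a right vertex with $y<0$. As $s\to0$, the map $P_s$ tends to $(x,y)$ and the lines of $(3)$ tend to $y=0$. Hence for small $s>0$, condition $(3)$ holds for these other vertices too, and no triangle degenerates.\cqfd

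\section{Twisting along a handle.}\label{twist}

\subsection{Admissible cylinders.}

Rotate $Y_*$ by $-\pi/2$, so that $J$ lies on a horizontal separatrix. Let $\Y$ be the component containing it of the space of surfaces of the same stratum and the same area, with a marked horizontal separatrix. For $Y\in\Y$, let $Q(Y,h,\vartheta)$ be obtained by adding a handle of height $h$ and twist $\vartheta\in\RR/|J|\ZZ$ along the initial segment of length $|J|$ of the separatrix. This is defined on an open subset of full measure of $\Y$. We have $Q(Y_*,h,0)=r_{-\pi/2}Q^h$.

A cylinder of $Q\in\Q$ is \emph{admissible} if some element of $\mathrm{GL}_2^+(\RR)$ sends $Q$ to a surface $Q(Y,h,\vartheta)$ with $h<h_0$, and this cylinder to the handle. The periods of the surface without the handle and the two sides of the parallelogram are local period coordinates on $\Q$. So an admissible cylinder stays admissible on nearby surfaces.

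The \emph{residues} of a class $b\in H^1(Q-\Sigma;\RR)$ are its values on small positive loops around the zeros.

\begin{lemm}\label{span}
Almost every $Q\in\Q$ has the following property. Let $b\in H^1(Q-\Sigma;\RR)$ be nonzero. Suppose that either all its residues vanish, or they are positive at all zeros of order $k_1$. Then $b$ is nonzero on the core of some admissible cylinder.
\end{lemm}

\dem Let $W(Q)\subset H_1(Q-\Sigma;\RR)$ be spanned by the cores of admissible cylinders. The set $\Q'$ where its dimension is maximal is open and $\mathrm{GL}_2^+(\RR)$-invariant, and $W$ is locally constant on $\Q'$. By (Q2), the complement of $\Q'$ is a finite union of submanifolds of positive complex codimension. So $\Q'$ has full measure, and $W|_{\Q'}$ extends to a flat subbundle over $\Q$. Handles are non-separating, so by (Q6) this subbundle maps onto $H_1(Q;\RR)$. Hence an element of its annihilator $W^\perp$ is determined by its residues. This settles the first case.

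Shearing an embedded cylinder gives a loop in $\Q$ whose monodromy is the Dehn twist. It preserves $W^\perp$ and the residues, so it fixes $W^\perp$ pointwise. Therefore $W^\perp$ vanishes on the core of every non-separating cylinder, on every surface of $\Q$.

Take a surface of $\Q(k_1,k_1,k_1,k_1)$ and a surface having the remaining orders of $\Q$, each with a non-separating cylinder. They exist by (Q1) and the addition of a handle. Make the two cylinders horizontal and of equal circumference, cut along their cores, and reglue crosswise. We get a surface of $\Q$ with two non-separating cylinders, whose cores bound a subsurface containing four zeros of order $k_1$ and no other. So for any element of $W^\perp$ over this surface, these four residues add up to zero. Parallel transport preserves the residues and the orders of the zeros, and $\Q$ is connected. This settles the second case.\cqfd

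\subsection{Convergence to the model.}

\begin{prop}\label{generic}
For almost every $Q\in\Q$, if $F$ is a bending of $Q$ such that $\sh F$ is nonzero on the core of some admissible cylinder, then $(Q,F)$ is good.
\end{prop}

\dem The horocycle flow $u_R=\left(\begin{smallmatrix}1&R\\0&1\end{smallmatrix}\right)$ sends $Q(Y,h,\vartheta)$ to $Q(u_RY,h,\vartheta+Rh)$. For fixed $h$, this is the product of a mixing flow by a rotation of the circle, so it is ergodic. By (Q7), for almost all $(Y,h,\vartheta)$:

\medskip\noindent
$\bullet$~ there is a sequence $R\to+\infty$ along which $u_RQ(Y,h,\vartheta)$ tends to $r_{-\pi/2}Q^h$;

\noindent
$\bullet$~ $Y$ has no horizontal saddle connection, and the horizontal flow of its orientation cover is uniquely ergodic.

\medskip\noindent
There are countably many cylinders, and for each of them the normalised data $(Y,h,\vartheta)$ depend submersively on $Q$. So for almost every $Q$, each admissible cylinder is non-vertical and is sent by a lower triangular matrix to the handle of a surface with these two properties. As goodness is invariant, we may assume that $Q=Q(Y,h,\vartheta)$ is such a surface, and that $\sh F$ takes a value $b\neq0$ on the core of its handle.

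Along the sequence above, put
$$M_R=\begin{pmatrix}1/R&0\\1&R\end{pmatrix}=\begin{pmatrix}1/R&-1\\1&0\end{pmatrix}u_R.$$
Then $M_RQ\to Q^h$, and the first coordinate on $M_RQ$ is $x/R$. We claim that
\begin{equation}\label{conv}
(M_RQ,\ F/R^2)\longrightarrow\Big(Q^h,\ \pm\frac{bh}{|J|}\,F^h\Big).
\end{equation}
The left-hand side is $M_R(Q,F)$, with its bending multiplied by a scalar. So the claim, Proposition \ref{good} and the openness of goodness prove the proposition.

Extend $F$ affinely on a geodesic triangulation of $Q$ containing the boundary of the handle, and let $\psi=\partial_xF$. Join a base point of $Q^h$ to a given vertex by a polygonal path, each segment of which lies in the handle or in its complement. Approximate it by such a path on $M_RQ$. Seen on $Q$, this path has boundedly many segments, each with $|\Delta x|=O(R)$ and $|\Delta y|=O(1)$. Normalise $F$ and $\psi$ to vanish at its origin.

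In a lift of the handle, \eqref{grad} shows that $\psi-bx/|J|$ is periodic, hence bounded, where $x$ increases along the oriented core. So $\psi$ changes by $b\,\Delta x/|J|+O(1)$ along a segment in the handle.

Outside the handle, the change of $\psi$ along a horizontal segment of $Y$ is a Birkhoff sum of its jumps across the edges. By unique ergodicity on the orientation cover, the average change per unit length converges, uniformly, to a constant. The deck involution gives the same segments in the opposite direction, so this constant is zero. Now let $T$ be large and fixed. A segment with $|\Delta y|=O(1)$ and $|\Delta x|\geqslant\sqrt R$ has slope tending to zero. Cut it into pieces of length $T$. Since $Y$ has no horizontal saddle connection, for $R$ large each piece crosses the same edges as at most two horizontal segments, apart from boundedly many crossings near a zero or near the slit. So $\psi$ changes by $o(T)$ on each piece. Shorter segments contribute $O(\sqrt R)$. It follows that $\psi$ changes by $o(R)$ along all our segments outside the handle, uniformly over their subsegments.

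Thus $\psi/R$ converges uniformly along the path to $\pm(bh/|J|)\,\varphi$, where $\varphi$ is the function defining $F^h$. The sign depends only on the orientation of the core. Since $\partial_yF$ is bounded, the value of $F/R^2$ at the vertex is
$$\int\frac\psi R\;d\Big(\frac xR\Big)+O(R^{-2}),$$
which gives \eqref{conv}.\cqfd

\section{Persistence of infinitely many cylinders.}

We can now prove Theorem \ref{main}, in the following equivalent form.

\begin{theo}
Every nonempty open subset $\U$ of $\F_{g,n}$ or of $\Pol_n$ contains a nonempty open subset on which $\liminf N(\cdot,L)/L>0$.
\end{theo}

\dem Choose $S\in\U$ by Proposition \ref{approx}, with the constant $n_0$ of Section \ref{embed}, and form the path $S_\eps$ of Section \ref{degen}. By Lemma \ref{limit}, there is a limit pair $(Q,F)$ such that $\sh F\neq0$ and $Q$ satisfies Lemma \ref{span} and Proposition \ref{generic}.

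The class $\sh F$ is a limit of positive multiples of $\beta$, transported along the ray. So its residues are those of $\beta$ multiplied by one nonnegative constant, up to a permutation of zeros of equal order. The zeros of order $k_1$ are those above $z_1$, where the residues of $\beta$ are positive. By Lemma \ref{span}, $\sh F$ is nonzero on the core of an admissible cylinder. By Proposition \ref{generic}, the pair $(Q,F)$ is good.

By Lemma \ref{return}, there is $S_\eps\in\U$ whose pull-back to the cover $Q_0$ has a geodesic triangulation with a toric configuration. Both persist when $S_\eps$ is replaced by any nearby flat metric, whatever its holonomy. Lemma \ref{count} applies to all these metrics.\cqfd

\begin{coro}\label{polyhedra}
For $n\geqslant4$, an open and dense set of convex polyhedra of $\RR^3$ with $n$ vertices has infinitely many cylinders of closed geodesics avoiding the vertices, with at least linear growth.
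\end{coro}

\dem The intrinsic metric defines locally a continuous map from these polyhedra, taken up to rigid motions, to $\F_{0,n}$. Both spaces have dimension $3n-6$, and the map is locally injective by Alexandrov's uniqueness theorem \cite{Ale}. So it is open, and the preimage of an open dense set is open and dense.\cqfd

\begin{thebibliography}{Mas88}\small
\bibitem[AA]{AA} P.~Apisa, J.~Aygun, \emph{Components of strata of $k$-differentials and their orbit closures}, arXiv:2604.26177.
\bibitem[Ale]{Ale} A.~D.~Alexandrov, \emph{Convex polyhedra}, Springer, 2005.
\bibitem[CE]{CE} J.~Chaika, A.~Eskin, \emph{Every flat surface is Birkhoff and Oseledets generic in almost every direction}, J. Mod. Dyn. 9 (2015).
\bibitem[DLR]{DLR} M.~Duchin, C.~Leininger, K.~Rafi, \emph{Length spectra and degeneration of flat metrics}, Invent. Math. 182 (2010).
\bibitem[EMM]{EMM} A.~Eskin, M.~Mirzakhani, A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\RR)$ action on moduli space}, Ann. of Math. 182 (2015).
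\bibitem[EMZ]{EMZ} A.~Eskin, H.~Masur, A.~Zorich, \emph{Moduli spaces of Abelian differentials: the principal boundary, counting problems, and the Siegel--Veech constants}, Publ. Math. IH\'ES 97 (2003).
\bibitem[Fil]{Fil} S.~Filip, \emph{Semisimplicity and rigidity of the Kontsevich--Zorich cocycle}, Invent. Math. 205 (2016).
\bibitem[For02]{For02} G.~Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002).
\bibitem[For26]{For26} G.~Forni, \emph{Existence of a periodic orbit for billiards in polygons}, arXiv:2606.10102.
\bibitem[Gal]{Gal} G.~Galperin, \emph{Convex polyhedra without simple closed geodesics}, Regul. Chaotic Dyn. 8 (2003).
\bibitem[GSV]{GSV} G.~Galperin, A.~Stepin, Ya.~Vorobets, \emph{Periodic billiard trajectories in polygons: generating mechanisms}, Russian Math. Surveys 47 (1992).
\bibitem[Gut]{Gut} R.~Guti\'errez-Romo, \emph{Simplicity of the Lyapunov spectra of certain quadratic differentials}, arXiv:1711.02006.
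\bibitem[Hoo]{Hoo} W.~P.~Hooper, \emph{Periodic billiard paths in right triangles are unstable}, Geom. Dedicata 125 (2007).
\bibitem[HS]{HS} W.~P.~Hooper, R.~E.~Schwartz, \emph{Billiards in nearly isosceles triangles}, J. Mod. Dyn. 3 (2009).
\bibitem[KZ]{KZ} M.~Kontsevich, A.~Zorich, \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. 153 (2003).
\bibitem[Lan]{Lan} E.~Lanneau, \emph{Connected components of the strata of the moduli spaces of quadratic differentials}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).
\bibitem[Mas82]{Mas82} H.~Masur, \emph{Interval exchange transformations and measured foliations}, Ann. of Math. 115 (1982).
\bibitem[Mas88]{Mas88} H.~Masur, \emph{Lower bounds for the number of saddle connections and closed trajectories of a quadratic differential}, in Holomorphic functions and moduli I, Springer, 1988.
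\bibitem[Mas92]{Mas92} H.~Masur, \emph{Hausdorff dimension of the set of nonergodic foliations of a quadratic differential}, Duke Math. J. 66 (1992).
\bibitem[MS]{MS} H.~Masur, J.~Smillie, \emph{Quadratic differentials with prescribed singularities and pseudo-Anosov diffeomorphisms}, Comment. Math. Helv. 68 (1993).
\bibitem[MW]{MW} M.~Mirzakhani, A.~Wright, \emph{Full-rank affine invariant submanifolds}, Duke Math. J. 167 (2018).
\bibitem[Mor]{Mor} T.~Morzadec, \emph{Laminations g\'eod\'esiques plates}, arXiv:1311.7586.
\bibitem[Sch]{Sch} R.~E.~Schwartz, \emph{Obtuse triangular billiards II: one hundred degrees worth of periodic trajectories}, Experiment. Math. 18 (2009).
\bibitem[Tro]{Tro} M.~Troyanov, \emph{Les surfaces euclidiennes \`a singularit\'es coniques}, Enseign. Math. 32 (1986).
\bibitem[Vee86]{Vee86} W.~Veech, \emph{The Teichm\"uller geodesic flow}, Ann. of Math. 124 (1986).
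\bibitem[Vee93]{Vee93} W.~Veech, \emph{Flat surfaces}, Amer. J. Math. 115 (1993).
\bibitem[Wat]{Wat} G.~L.~Watson, \emph{On integers $n$ relatively prime to $[\alpha n]$}, Canad. J. Math. 5 (1953).
\bibitem[Wri]{Wri} A.~Wright, \emph{The field of definition of affine invariant submanifolds of the moduli space of abelian differentials}, Geom. Topol. 18 (2014).
\bibitem[Zor]{Zor} A.~Zorich, \emph{Flat surfaces}, in Frontiers in number theory, physics, and geometry I, Springer, 2006.
\end{thebibliography}

\end{document}
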